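\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\QQ}{\mathbb Q}\newcommand{\CC}{\mathbb C}
\newcommand{\Qb}{\overline{\mathbb Q}}\newcommand{\g}{\mathfrak g}
\newcommand{\cC}{\mathcal C}\newcommand{\cK}{\mathcal K}
\newcommand{\git}{/\!\!/}\newcommand{\sm}{\mathrm{sm}}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Mod}{Mod}\DeclareMathOperator{\PMod}{PMod}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\tr}{tr}
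\newcommand{\para}[1]{\medskip\noindent\textbf{#1.}}
\newcommand{\step}[2]{\par\smallskip\noindent\textbf{Step #1: #2.}}

\title{Hilbert irreducibility for character varieties:\\ from Dehn twists to covers of tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a simple simply connected Chevalley group and let $X$ be the $G$-character variety of a surface of genus $g\ge 3$. Corvaja and Zannier asked when Zariski density of integral points can be upgraded to Hilbert irreducibility, and we answer their question for $X$. When the surface is closed, we prove that the characters of representations into $G(\ZZ)$ are not thin, and that no Zariski dense mapping class group orbit over a number field is thin. For punctured surfaces, the statement about orbits holds whenever the boundary classes are regular semisimple, and it holds with respect to ramified covers for all boundary classes. The proof finds a single Dehn twist that moves finitely many given branch divisors, and then works on the tori swept out by that twist.
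\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Sigma$ be an oriented surface of genus $g$ with $n\ge0$ punctures, with fundamental group
\[
\pi=\langle a_1,b_1,\dots,a_g,b_g,c_1,\dots,c_n \mid [a_1,b_1]\cdots[a_g,b_g]\,c_1\cdots c_n=1\rangle ,
\]
and let $G$ be a simple simply connected Chevalley group, such as $\SL_r$ or $\mathrm{Sp}_{2r}$. Fix a number field $k$ and boundary data $\mathbf t=(t_1,\dots,t_n)\in (G\git G)(k)^n$, and let $\cC_j$ be the fiber of $G\to G\git G$ over $t_j$. For $G=\SL_r$ this amounts to fixing a characteristic polynomial at each puncture. The \emph{representation variety} and the \emph{character variety} are
\[
R=\{\rho\in\Hom(\pi,G)\mid \rho(c_j)\in\cC_j\text{ for all }j\},\qquad X=R\git G .
\]
The pure mapping class group $\PMod(\Sigma)$ acts on $X$ and preserves integral points. Coccia--Litt \cite{CL} used this action to show, for $G=\SL_2$, that integral points become Zariski dense after a finite extension of $k$. In this paper we show that the integral points satisfy Hilbert's irreducibility theorem.

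Let $V$ be a normal geometrically irreducible variety over $k$. By a \emph{cover} of $V$ we mean a finite surjective morphism $Y\to V$ with $Y$ normal and geometrically irreducible. It is \emph{ramified} if it is branched over some prime divisor. A subset of $V(k)$ is \emph{thin} \cite[\S3.1]{Ser} if it is contained in
\[
Z(k)\cup f_1(Y_1(k))\cup\dots\cup f_s(Y_s(k))
\]
for a proper closed subset $Z$ and covers $f_j:Y_j\to V$ of degree at least two. It is \emph{strongly thin} if the covers can all be taken to be ramified. Hilbert's theorem says that $\ZZ^m\subset\mathbb A^m(\QQ)$ is not thin.

Corvaja and Zannier \cite{CZ17} asked whether the rational or integral points of a simply connected variety, once they are Zariski dense, must be non-thin after enlarging the ground ring. Without simple connectivity one expects that they are not strongly thin. See \cite[Problem 1.4]{Coc23} for the integral version. The problem is usually stated for smooth varieties, and it makes equal sense for normal ones. It is open in general. We solve it for the varieties $X$ when $g\ge3$, in two forms.
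\begin{enumerate}
\item For closed surfaces, the points of $X$ over $\ZZ$ itself are not thin.
\item For any number of punctures, the expected conclusion holds for each Zariski dense mapping class group orbit separately.
\end{enumerate}

\para{Closed surfaces}
The first theorem has no density hypothesis.

\begin{theorem}[Hilbert irreducibility over $\ZZ$]\label{thm:closed}
Let $g\ge3$ and $n=0$. Then the image of $\Hom(\pi,G(\ZZ))$ in $X(k)$ is not thin, for any number field $k$.
\end{theorem}

\noindent Concretely, given finitely many irreducible polynomials $P_j(y)$ over the function field $\QQ(X)$, there is a representation $\pi\to G(\ZZ)$ at which all the $P_j$ specialize to irreducible polynomials over $\QQ$; see \cite[\S3.3]{Ser}. This is more than the general problem predicts, since there is a smooth simply connected affine surface whose $\ZZ$-points are dense and thin \cite{CZ26}.

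\para{Mapping class group orbits}
Call $\mathbf t$ \emph{regular} if each $\cC_j$ is a regular semisimple conjugacy class. For $G=\SL_r$ this says that the prescribed characteristic polynomials have no repeated roots. The condition is empty when $n=0$.

\begin{theorem}[Dense orbits are not thin]\label{thm:orbit}
Let $g\ge3$, and let $n$ and $\mathbf t$ be arbitrary. Let $\Omega\subset X(k)$ be Zariski dense and invariant under a finite-index subgroup of $\PMod(\Sigma)$. Then
\begin{enumerate}
\item $\Omega$ is not strongly thin;
\item if $\mathbf t$ is regular, then $\Omega$ is not thin.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
Let $g\ge3$ and let $\mathbf t$ be integral. If $X(\mathcal O_k)$ is Zariski dense, then it is not strongly thin. If moreover $\mathbf t$ is regular, then it is not thin.
\end{corollary}

\noindent The density hypothesis holds after a finite extension of $k$ for $G=\SL_2$ by the preprint \cite{CL}, and for $G=\SL_r$ with quasi-unipotent boundary data by the preprint \cite{OAI}. Neither result is used in the proofs of Theorems \ref{thm:closed} and \ref{thm:orbit}.

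\begin{remark}
Regularity cannot be omitted in part (2). Take $G=\SL_2$, $n\ge2$ and trace $2$ at the first two punctures. For $\rho\in R(k)$ with $\rho(c_1),\rho(c_2)\neq1$, write $\rho(c_j)v=v+\alpha_j\det(v,v_j)v_j$ with $\alpha_j\in k^\times$ and $v_j\in k^2$. Mapping classes conjugate $\rho(c_j)$ within $\SL_2(k)$, so they preserve the square class of $\alpha_j$. Hence the nonzero values of
\[
2-\tr\rho(c_1c_2)=\alpha_1\alpha_2\det(v_1,v_2)^2
\]
on the orbit of $\rho$ lie in one square class. This function is not a square in $\Qb(\cC_1\times\cC_2)$, and so by Lemma \ref{lem:R} it is not a square in $\Qb(X)$. Every such orbit is therefore thin, including the dense ones constructed in \cite{CL}.
\end{remark}

The proof of Theorem \ref{thm:orbit} starts from the fact that the Dehn twist about $a_1$ acts by $\rho(b_1)\mapsto\rho(b_1)\rho(a_1)$. It is thus a translation along a family of tori, the centralizers of $\rho(a_1)$. Given finitely many covers of $X$, we make three observations.
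\begin{enumerate}
\item No prime divisor of $R$ is invariant under the mapping class group (Proposition \ref{prop:nodiv}). With the Skolem--Mahler--Lech theorem, this yields \emph{one} Dehn twist over whose tori \emph{all} the covers remain ramified (Proposition \ref{prop:onetwist}).
\item The powers of $\rho(a_1)$ may be dense only in a subtorus that we cannot control. A uniform toric Bertini theorem shows that this is harmless outside a proper closed subset of $R$ (Proposition \ref{prop:tori}).
\item When $\mathbf t$ is regular, every nontrivial cover of $R$ is ramified (Proposition \ref{prop:sc}).
\end{enumerate}

\para{Relationship to previous work}
Theorem \ref{thm:orbit} is a nonlinear counterpart of Hilbert irreducibility for Zariski dense subgroups of algebraic groups, proved for linear groups by Corvaja \cite{Cor} and Zannier \cite{Zan} and for abelian varieties in \cite{CDJLZ}. The earlier results on relative character varieties that we know of concern cubic surfaces. Corvaja--Zannier \cite{CZ17} point out that the methods of Bourgain--Gamburd--Sarnak \cite{BGS} should show that Markoff triples are not thin. Coccia \cite{Coc19,Coc23} proves the potential integral Hilbert property for smooth affine cubic surfaces and for simply connected complements of anticanonical curves in del Pezzo surfaces. The results of \cite{CL,OAI} reach higher dimension, and their conclusion is Zariski density. The idea of escaping covers by means of several fibrations in algebraic groups is due to Corvaja--Zannier \cite{CZ17} and was developed by Demeio \cite{Dem} and Coccia. The use of twist tori to spread out integral points on $X$ follows Coccia--Litt, who build on work of Whang.

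\para{Organization of the paper}
Section \ref{sec:geom} describes $R$ and its covers. Section \ref{sec:twists} studies how Dehn twists act on divisors. Theorem \ref{thm:orbit} is proved in Section \ref{sec:arith}. Section \ref{sec:dense} supplies the density statement needed to deduce Theorem \ref{thm:closed}. We assume $g\ge3$ throughout and do not treat lower genus; see Question \ref{q}.

\section{Geometry of the representation variety}\label{sec:geom}

Here we show that $R$ is normal and irreducible, and we determine which covers of $X$ ramify over it. Outside Section \ref{sec:arith} we work over $\CC$. Let $\g$ be the Lie algebra of $G$, let $T$ be a split maximal torus, and let $\ell=\dim T$. Since $G$ is semisimple and simply connected, each ring $\CC[G^m]$ is factorial and its units are constant. We write
\[
A_i=\rho(a_i),\qquad B_i=\rho(b_i),\qquad H_i=(A_i,B_i),\qquad C=(\rho(c_1),\dots,\rho(c_n))\in\cC=\textstyle\prod_j\cC_j,
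\]
and call $H_i$ the $i$-th \emph{handle} of $\rho$. By Steinberg \cite{Ste}, each $\cC_j$ is an irreducible normal complete intersection, and it contains an open conjugacy class whose complement has codimension at least two.

\subsection{Products of commutators}
Let $\mu_h:G^{2h}\to G$ be the product of $h$ commutators. The next lemma is known; the counting argument in its proof is that of Liebeck--Shalev.

\begin{lemma}\label{lem:mu}
\begin{enumerate}
\item For $h\ge2$, the map $\mu_h$ is flat and surjective with irreducible fibers.
\item The map $\mu_1$ is surjective with irreducible general fiber, and its critical locus $\cK\subset G^2$ has codimension at least two.
\item The map $\mu_1$ has a rational section.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By Frobenius's formula, the fiber over $x\in G(\mathbb F_q)$ has $|G(\mathbb F_q)|^{2h-1}\sum_\chi \chi(x)\chi(1)^{1-2h}$ rational points, where $\chi$ runs over the irreducible characters. The sum differs from $1$ by at most $\sum_{\chi\ne1}\chi(1)^{-2}$, which tends to $0$ as $q\to\infty$ \cite[Theorem 1.1]{LS}. Every component of a fiber has dimension at least $(2h-1)\dim G$. By the Lang--Weil estimate, each fiber over $\overline{\mathbb F}_p$ is therefore irreducible of exactly this dimension. The property is constructible on $G_\ZZ$, so it holds in characteristic zero too. An equidimensional morphism of smooth varieties is flat.

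(2) Surjectivity is Ree's theorem \cite{Ree}. Since $[A,B]^{-1}=[B,A]$, the fiber square $G^2\times_GG^2$ is isomorphic to $\mu_2^{-1}(1)$. It is irreducible, and hence so is the general fiber of $\mu_1$. A pair is critical exactly when it fixes some nonzero $Y\in\g$ \cite{Gol84}, and we may take $Y$ semisimple or nilpotent. The centralizers $M$ of such elements form finitely many conjugacy classes, and each has codimension at least two in $G$. The pairs lying in a conjugate of $M$ form a set of dimension at most $(\dim G-\dim M)+2\dim M\le 2\dim G-2$.

(3) Let $K=\CC(G)$. By Gauss decomposition with prescribed semisimple part \cite{CEG}, every noncentral element of $G(K)$ is $G(K)$-conjugate to a product $vu$ of elements of the two standard opposite maximal unipotent subgroups. For regular $t\in T(\CC)$, the elements $vt$ and $t^{-1}u$ are $G(K)$-conjugate to $t$ and $t^{-1}$. Thus $vu$ is a commutator in $G(K)$. Apply this to the generic point of $G$.
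\end{proof}

\begin{lemma}\label{lem:R}
\begin{enumerate}
\item The projection of $R$ that forgets any $h\ge2$ handles is flat and surjective with irreducible fibers. So are the maps $H_i:R\to G^2$, $A_1:R\to G$ and $C:R\to\cC$.
\item The projection that forgets one handle is surjective.
\item $R$ and $X$ are irreducible and normal.
\end{enumerate}
\end{lemma}

\begin{proof}
After conjugating the forgotten variables by words in the remaining ones, the projection that forgets $h$ handles becomes a base change of $\mu_h$. This gives (2) and the first assertion of (1). The second assertion follows by first forgetting $g-1\ge2$ handles. It also follows that $R$ is irreducible and Cohen--Macaulay. It is smooth wherever $H_1\notin\cK$ and $C$ is a smooth point of $\cC$, and by flatness the remaining locus has codimension at least two. So $R$ is normal, and therefore $X$ is normal.
\end{proof}

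Under any of the maps in (1), the preimage of an irreducible closed set is irreducible of the same codimension. We use this repeatedly.

\subsection{Covers of $R$ and $X$}
Write $p:R\to X$ for the quotient map.

\begin{lemma}\label{lem:pull}
Let $Y\to X$ be a cover. Then $\CC(Y)\otimes_{\CC(X)}\CC(R)$ is a field, so it defines a cover $Y'\to R$ of the same degree. If $Y\to X$ is ramified, then so is $Y'\to R$.
\end{lemma}

\begin{proof}
Suppose $f\in\CC(R)$ is algebraic over $\CC(X)$. After multiplying by a nonzero invariant, we may assume $f$ is integral over $\CC[X]$. Then $f\in\CC[R]$ by normality. Its $G$-orbit is finite, so $f\in\CC[X]$. Hence $\CC(X)$ is algebraically closed in $\CC(R)$, which proves the first claim.

Call a tuple in $G$ \emph{good} if it lies in no proper parabolic subgroup and its centralizer is the center of $G$. Good representations form an open set on which $p$ is a principal bundle for the adjoint group \cite{JM}, so $p$ is smooth there. Let $E\subsetneq G^2$ be the closed set of pairs that are not good. A representation that is not good has $H_1,H_2\in E$. The components of $\{H_1\in E\}$ are the preimages of the components of $E$, and $H_2$ takes every value on each of them by Lemma \ref{lem:R}(2). So the complement of the good locus has codimension at least two in $R$.

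Let $\Delta\subset X$ be a prime divisor over which $Y$ is branched. It is Cartier at its general point and $p$ is surjective, so $p^{-1}(\Delta)$ has a component of codimension one. This component meets the good locus. Smooth base change preserves normality and ramification, so $Y'$ is branched over it.
\end{proof}

For closed surfaces, statements close to the following one appear in \cite{Li,BL}. We give a direct proof that allows punctures.

\begin{proposition}\label{prop:sc}
If $\mathbf t$ is regular, then the smooth locus $R^{\sm}$ is simply connected. Consequently every cover of $R$ of degree at least two is ramified.
\end{proposition}

\begin{proof}
The second claim follows from the first by purity of the branch locus. Put $\Pi=\pi_1(R^{\sm})$.

\step{1}{The group $\Pi$ is abelian}
For $i=1,2$, let $p_i:R^{\sm}\to G^{2g-2}\times\cC$ forget the $i$-th handle. The target is smooth and simply connected because $\cC_j\cong G/T$. Let $G^\circ\subset G$ be a dense open set over which $\mu_1$ is smooth and a fiber bundle with connected fibers. Call a fiber of $p_i$ \emph{general} if $\mu_1(H_i)\in G^\circ$ on it. These fibers form a bundle over a connected open set.

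The locus $\{H_i\in\cK\}$ has codimension at least two in $R$, and all fibers of $\mu_1$ are nonempty of dimension at least $\dim G$. So, outside a subset of codimension two in the target, every fiber of $p_i$ contains a point where $p_i$ is smooth. For such a morphism of smooth connected varieties with connected general fiber $\Phi$, the sequence of fundamental groups of $\Phi$, the source and the target is exact \cite[Lemma 1.5]{Nor}. Thus the fundamental group of every general fiber of $p_i$ surjects onto $\Pi$.

For $x_1,x_2\in G^\circ$, the variety $R^{\sm}$ contains a product $\mu_1^{-1}(x_1)\times\mu_1^{-1}(x_2)\times\{\mathrm{pt}\}$. The fundamental groups of the two factors commute and each surjects onto $\Pi$. So $\Pi$ is abelian.

\step{2}{There are no cyclic covers}
If $\Pi\neq1$, then $R^{\sm}$ has a connected cyclic \'etale cover of some degree $m>1$. By Step 1 it is connected over each general fiber of $p_1$.

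Fix $H_4,\dots,H_g$ and $C$. Lemma \ref{lem:mu}(3) lets us solve the surface relation for $H_3$ as a regular function of $\mu_2(H_1,H_2)$, on a dense open set $G'\subset G$. This defines a morphism
\[
s:U=\{(H_1,H_2)\in\mu_2^{-1}(G')\mid H_1\notin\cK\}\longrightarrow R^{\sm}.
\]
As $U$ is open in $G^4$, its Picard group is trivial. So the pullback of the cover to $U$ has the form $y^m=f$ for a unit $f$ on $U$. The divisor of $f$ on $G^4$ is supported on $\mu_2^{-1}(G\setminus G')$. The pullback under $\mu_2$ of a prime divisor is irreducible by Lemma \ref{lem:mu}(1), and it is reduced because $\mu_2$ is smooth outside codimension two. Hence $f=f_0\circ\mu_2$ for some $f_0\in\CC(G)$.

The cover is therefore trivial over $\mu_1^{-1}(x_1)\times\{H_2\}$ whenever $x_1\in G^\circ$ and $x_1\mu_1(H_2)\in G'$. But $s$ maps this set isomorphically onto a general fiber of $p_1$, a contradiction.
\end{proof}

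\section{Dehn twists and divisors}\label{sec:twists}

We now look for a Dehn twist that moves each of finitely many given divisors. Let $\Gamma<\Aut(\pi)$ be the pure mapping class group of $\Sigma$ with the base point as an extra marked point. It acts on $R$, and its action on $X$ factors through $\PMod(\Sigma)$. Let $\tau\in\Gamma$ be the twist about $a_1$, with the sign chosen so that it acts on $R$ by
\[
\tau:\ B_1\longmapsto B_1A_1
\]
and fixes the other coordinates. The group $\Gamma$ is generated by twists about nonseparating curves \cite[Chapter 4]{FM}, that is, by the conjugates of $\tau$.

\subsection{There are no invariant divisors}
Let $\Mod_h^1$ be the mapping class group of a genus $h$ surface with one boundary component. It acts on $G^{2h}$ and preserves $\mu_h$. We need the following ergodicity theorem.

\begin{theorem}[Pickrell--Xia \cite{PX}]\label{thm:PX}
Let $K$ be a compact connected Lie group and let $h\ge2$. For every conjugacy class in $K$, the group $\Mod_h^1$ acts ergodically on each component of the moduli space of $K$-representations with boundary holonomy in that class.
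\end{theorem}

\begin{lemma}\label{lem:inv}
For $h\ge2$, every $\Mod_h^1$-invariant function $f\in\CC[G^{2h}]$ is constant on the general fiber of $\mu_h$.
\end{lemma}

\begin{proof}
Let $K<G$ be maximal compact. For almost every point of $K^{2h}$, its image $x$ under $\mu_h$ is a regular value and generates a dense subgroup of the maximal torus $Z_K(x)$. The boundary twist acts on $V_x=K^{2h}\cap\mu_h^{-1}(x)$ as conjugation by $x^{\pm1}$. So $f|_{V_x}$ descends to the moduli space $V_x/Z_K(x)$, and it is locally constant by Theorem \ref{thm:PX}. Thus $df$ vanishes on $\ker d\mu_h$ at a Zariski dense set of points, and hence wherever $\mu_h$ is smooth. The general fiber is smooth and irreducible.
\end{proof}

\begin{proposition}\label{prop:nodiv}
No prime divisor of $R$ is $\Gamma$-invariant.
\end{proposition}

\begin{proof}
Suppose $D$ is an invariant prime divisor.

\step{1}{Forgetting all handles but one}
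Put $h=g-1$ and $N=G^2\times\cC$. Let $r:R\to N$ forget either the first $h$ or the last $h$ handles. Then $R=G^{2h}\times_GN$ for a surjective map $\nu:N\to G$, and $\Gamma$ contains a copy of $\Mod_h^1$ that acts on the first factor only. We claim that $D$ does not dominate $N$.

If it does, then over a dense open set $N^\circ\subset N$ it meets each fiber of $r$ in a nonempty set of codimension one. Choose a locally closed subvariety $N'\subset N^\circ$ of dimension $\dim G$ on which $\nu$ is dominant. Let $E$ be the closure of the image of $D\cap r^{-1}(N')$ in $G^{2h}$. Then $E$ is $\Mod_h^1$-invariant and $\dim E\le\dim G^{2h}-1$. Moreover $E$ contains a divisor of the general fiber of $\mu_h$, so it has a component of codimension one that dominates $G$.

Let $f$ be a reduced equation for the union of the codimension one components of $E$. The group $\Mod_h^1$ rescales $f$ by a character, and its abelianization is finite \cite[Chapter 5]{FM}. So a power of $f$ is invariant, and $f$ is constant on the general fiber of $\mu_h$ by Lemma \ref{lem:inv}. Since $f$ has a zero on that fiber, $f=0$. This contradiction proves the claim.

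The preimage of $\overline{r(D)}$ is now a proper irreducible closed set containing $D$, so it equals $D$.

\step{2}{Reducing to the punctures}
By Step 1, membership in $D$ depends only on $(H_g,C)$, and it also depends only on $(H_1,C)$. Every triple $(H_1,H_g,C)$ occurs in $R$ by Lemma \ref{lem:R}(2). So membership depends only on $C$, and $D$ is the preimage of a prime divisor $D_0\subset\cC$. When $n=0$ this is already impossible.

\step{3}{Moving the punctures}
For $1\le j\le n$, let $e=b_ga_g^{-1}b_g^{-1}c_1\cdots c_j$. The twist about this simple loop is the automorphism
\[
b_g\longmapsto eb_g,\qquad c_i\longmapsto ec_ie^{-1}\quad(i\le j),
\]
which fixes the other generators. For a given $C$, the handle $H_g$ is arbitrary, so $\rho(e)$ takes every value in $G$. Hence $D_0$ is invariant under simultaneous conjugation of the first $j$ coordinates, for each $j$. It is therefore invariant under $G^n$. But $G^n$ has an open orbit in $\cC$ whose complement has codimension at least two, so it preserves no divisor.
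\end{proof}

\subsection{One twist for finitely many divisors}
Let $q:R\to Q$ be the map that replaces the coordinate $B_1$ by $B_1A_1B_1^{-1}$, where $Q$ is the closure of the image. The fiber of $q$ through $\rho$ is obtained by replacing $B_1$ by $B_1z$ with $z\in Z_G(A_1)$. When $A_1$ is regular semisimple, this fiber is a torus of dimension $\ell$, and $\tau$ acts on it by translation. Call a prime divisor of $R$ \emph{horizontal} if it dominates $Q$.

To recognize horizontal divisors we use Goldman's twist flows \cite{Gol86}. Let $\theta_1,\dots,\theta_\ell$ be the fundamental characters of $G$. Using the Killing form, define $\Theta_i:G\to\g$ by $\langle\Theta_i(A),Y\rangle=\frac{d}{ds}\big|_{s=0}\theta_i(Ae^{sY})$. The vectors $\Theta_i(A)$ are fixed by $\Ad A$, and they form a basis of the Lie algebra of $Z_G(A)$ when $A$ is regular semisimple. Let $\xi_i$ be the algebraic vector field on $R$ with flow $B_1\mapsto B_1e^{s\Theta_i(A_1)}$.

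\begin{lemma}\label{lem:dich}
Let $D\subset R$ be a prime divisor.
\begin{enumerate}
\item If $D$ is not horizontal, then $\tau D=D$ and every $\xi_i$ is tangent to $D$.
\item If $D$ is horizontal, then $A_1:D\to G$ is dominant and some $\xi_i$ is not tangent to $D$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $A_1|_D$ is not dominant, then $D$ is the preimage of a divisor in $G$, and both assertions hold. Otherwise $A_1$ is regular semisimple at the general point of $D$. The fibers of $q|_D$ have dimension at least $\dim D-(\dim Q-1)=\ell$. So $D$ is the closure of a union of torus fibers of $q$, each of which is preserved by $\tau$ and by the flows.

(2) Dominance holds because $A_1$ factors through $q$. The divisor $D$ meets the general fiber of $q$ in a nonempty proper subset. The flows act transitively on that fiber, so they cannot all preserve $D$.
\end{proof}

\begin{lemma}\label{lem:SML}
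Let $D$ be a prime divisor, let $\gamma\in\Gamma$, and let $\sigma$ be a conjugate of $\tau$. The set of $m\in\ZZ$ for which $\gamma\sigma^mD$ is not horizontal is either finite or all of $\ZZ$.
\end{lemma}

\begin{proof}
Absorbing the conjugating element into $\gamma$ and $D$, we may assume $\sigma=\tau$. If $D$ is not horizontal, then $\tau^mD=D$ for all $m$ and we are done. So let $D$ be horizontal. By Lemma \ref{lem:dich}, the divisor $\gamma\tau^mD$ fails to be horizontal exactly when all the fields $\zeta_{i,m}=\tau^{-m}_*\gamma^{-1}_*\xi_i$ are tangent to $D$.

Fix a faithful linear representation of $G$. By avoiding countably many proper closed subsets of $D$, choose a point $\rho\in D$, smooth on both $D$ and $R$, with two properties. First, each $\zeta_{i,m}$ that is not tangent to $D$ fails to be tangent at $\rho$. Second, $A_1$ is semisimple and its eigenvalues generate a torsion-free group $\Lambda$. The second property can be arranged because $A_1|_D$ is dominant.

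Diagonalizing $A_1$ shows that the entries of $A_1^m$, and those of the derivative of $A\mapsto A^{-m}$ at $A_1$, have the form $\sum_{\lambda\in\Lambda}p_\lambda(m)\lambda^m$, a finite sum with polynomials $p_\lambda$. The same is then true of the coordinates of
\[
\zeta_{i,m}(\rho)=d\tau^{-m}\big((\gamma_*^{-1}\xi_i)(\tau^m\rho)\big).
\]
So tangency of $\zeta_{i,m}$ to $D$ is the vanishing of one such exponential polynomial in $m$. No ratio of distinct elements of $\Lambda$ is a root of unity. By the Skolem--Mahler--Lech theorem \cite{Lec}, such an exponential polynomial has finitely many integer zeros or vanishes identically.
\end{proof}

\begin{proposition}\label{prop:onetwist}
For any prime divisors $D_1,\dots,D_s\subset R$, there is $\gamma\in\Gamma$ such that $\gamma D_1,\dots,\gamma D_s$ are all horizontal.
\end{proposition}

\begin{proof}
Let $E_j=\{\gamma\in\Gamma\mid\gamma D_j\text{ is not horizontal}\}$. If $E_j=\Gamma$, then every conjugate of $\tau$ preserves $D_j$ by Lemma \ref{lem:dich}(1), contrary to Proposition \ref{prop:nodiv}. So there is $\gamma_j\notin E_j$. Choose conjugates $\sigma_1,\dots,\sigma_r$ of $\tau$ such that the image of
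\[
w:\ZZ^r\to\Gamma,\qquad w(m_1,\dots,m_r)=\sigma_1^{m_1}\cdots\sigma_r^{m_r}
\]
contains every $\gamma_j$. Each $w^{-1}(E_j)$ is a proper subset of $\ZZ^r$. By Lemma \ref{lem:SML}, it meets each line parallel to a coordinate axis in a finite set or contains that line.

If finitely many sets with this last property cover $\ZZ^r$, then one of them is $\ZZ^r$. Indeed, by induction on $r$ each slice $\ZZ^{r-1}\times\{m\}$ lies in one of the sets. Some set then contains infinitely many slices, and so it contains every line in the last direction. Hence the $E_j$ do not cover $\Gamma$.
\end{proof}

\section{Proof of Hilbert irreducibility for orbits}\label{sec:arith}

This section proves Theorem \ref{thm:orbit}. We begin with a version of Hilbert irreducibility on tori that is uniform in families.

\subsection{Covers of tori}
Let $S$ be a split torus. Call a monic polynomial $\varphi(z,y)\in\Qb[S][y]$ \emph{stable} if $\varphi(z^m,y)$ is irreducible for every $m\ge1$. This is Zannier's pull-back condition. On $T\cong\mathbb G_m^\ell$, we say that $\varphi$ has \emph{size at most $d$} if all its exponents have absolute value at most $d$. We use the following two theorems.

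\begin{theorem}[Zannier {\cite[Theorem 1]{Zan}}]\label{thm:Z}
Let $L$ be a number field, let $\varphi_1,\dots,\varphi_s\in L[S][y]$ be stable, and let $b\in S(L)$ generate a Zariski dense subgroup. There is a coset of a finite-index subgroup of $\langle b\rangle$ such that, over each of its points, the fiber of every hypersurface $\{\varphi_i=0\}$ is irreducible over $L$.
\end{theorem}

\begin{theorem}[Fuchs--Mantova--Zannier {\cite[Theorem 1.5 and its Addendum]{FMZ}}]\label{thm:FMZ}
For each $d$ there is a finite set $\Xi$ of nontrivial characters of $T$ with the following property. If $\varphi$ is stable of size at most $d$, and $S\subset T$ is a subtorus on which no $\chi\in\Xi$ is trivial, then $\{\varphi=0\}\cap(S\times\mathbb A^1)$ is irreducible.
\end{theorem}

Call an irreducible monic $f\in\Qb[T][y]$ \emph{ramified} if the normalization of $\{f=0\}$ is a ramified cover of $T$.

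\begin{proposition}\label{prop:tori}
For each $d$ there is a finite set $\Xi$ of nontrivial characters of $T$ with the following property. Let $f_1,\dots,f_s$ be ramified of size at most $d$, with each $f_i(1,y)$ separable. Let $L$ be a number field, and let $a\in T(L)$ be such that $\chi(a)$ is not a root of unity for any $\chi\in\Xi$. Then the Zariski closure of
\[
\{a^m\mid m\in\ZZ,\ \text{no }f_i(a^m,y)\text{ has a root in }L\}
\]
contains the identity of $T$.
\end{proposition}

\begin{proof}
Put $N=d!$.

\step{1}{Passing to stable polynomials}
Let $S$ be any split torus and let $K=\Qb(S)$. Let $K_m$ be the extension of $K$ given by the $m$-th power map, and let $K_\infty=\bigcup_mK_m$. Suppose $\alpha$ has degree at most $d$ over $K$. Then $K(\alpha)\cap K_\infty$ is abelian over $K$ of exponent dividing $N$, so it lies in $K_N$. Since $K_\infty/K$ is Galois, $\alpha$ has the same degree over $K_N$ as over $K_\infty$. In other words:
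\begin{equation}\tag{$*$}
\text{if $f$ is monic of degree at most $d$ in $y$, then the irreducible factors of $f(z^N,y)$ are stable.}
\end{equation}
The roots of $f_i$ do not lie in $K_\infty$, because the power maps are \'etale. So each irreducible factor $\varphi$ of $f_i(z^N,y)$ is stable of degree at least two in $y$. The polynomials $\psi=\varphi(z^N,y)$ are stable as well, and their product is $f_i(z^{N^2},y)$. Their size is bounded in terms of $d$. Let $\Xi$ be the set given by Theorem \ref{thm:FMZ} for that bound, which we may take to be nonempty.

\step{2}{Restricting to a subtorus}
Let $S$ be the identity component of the Zariski closure of $\langle a\rangle$, and let $b$ be a positive power of $a$ that lies in $S$. Then $\langle b\rangle$ is dense in $S$, and no $\chi\in\Xi$ is trivial on $S$. By Theorem \ref{thm:FMZ}, the zero set of each $\psi|_S$ is irreducible. Since $\psi(1,y)$ is separable, $\psi|_S$ is an irreducible polynomial. It is stable, by $(*)$ applied to $\varphi|_S$.

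Enlarge $L$ so that all the $\psi$ are defined over it, and apply Theorem \ref{thm:Z} to the $\psi|_S$. From the resulting coset, discard the points where some $\psi$ has a multiple root. What remains is Zariski dense in $S$. At each remaining point $z$, no $f_i(z^{N^2},y)$ has a root in $L$. The points $z^{N^2}$ are powers of $a$ and are dense in $S$.
\end{proof}

\subsection{Escaping finitely many covers}

\begin{proof}[Proof of Theorem \ref{thm:orbit}]
Let $Z\subsetneq X$ be closed and let $Y_1,\dots,Y_s$ be covers of $X$ over $k$ of degree at least two. In case (1), assume that they are ramified. We must find a point of $\Omega\setminus Z$ that lifts to none of the sets $Y_j(k)$.

\step{1}{Choosing the twist}
Let $Y'_j\to R$ be the covers of Lemma \ref{lem:pull}. Each is branched over some prime divisor $D_j$. This follows from Lemma \ref{lem:pull} in case (1) and from Proposition \ref{prop:sc} in case (2). Translate $\Omega$, $Z$ and the covers by the element $\gamma$ of Proposition \ref{prop:onetwist}. The hypotheses are unchanged, and now every $D_j$ is horizontal. Fix $m_0\ge1$ with $\tau^{m_0}\Omega=\Omega$.

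\step{2}{Restricting the covers to the tori}
Choose an element of $k[Y_j]$ that generates $k(Y_j)$ over $k(X)$, and let $P_j\in k[X][y]$ be its minimal polynomial. If $x\in X(k)$ lifts to $Y_j(k)$, then $P_j(x,y)$ has a root in $k$.

Suppose $\rho\in R(\Qb)$ has $A_1=uau^{-1}$ with $a\in T(\Qb)$ regular and $u\in G(\Qb)$. For $z\in T$, let $\rho_z$ be obtained from $\rho$ by replacing $B_1$ by $B_1uzu^{-1}$. The map $z\mapsto\rho_z$ identifies $T$ with the fiber of $q$ through $\rho$, and
\[
\tau^m\rho=\rho_{a^m}.
\]
The polynomials $F_j(z,y)=P_j(p(\rho_z),y)$ are monic in $y$. They and their monic factors have size at most some $d$ that is independent of $\rho$ and $u$.

We claim that for $\rho$ in a dense open set $U\subset R$, every irreducible factor of every $F_j$ is ramified. The generic fiber of $Y_j'\to Q$ is normal and irreducible. It is ramified over the generic fiber of $q$, because $D_j$ is horizontal. Over an algebraic closure of the function field of $Q$ it becomes a disjoint union of normal varieties, which the Galois group permutes transitively. So each of them is ramified. This property spreads out to the fibers over a dense open subset of $Q$. The components of such a fiber are the normalizations of the components of $\{F_j=0\}$, provided that the discriminant of $P_j$ is nonzero at $\rho$. The claim follows.

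Shrink $U$ so that on it $A_1$ is regular semisimple, $p(\rho)\notin Z$, and every $P_j(p(\rho),y)$ is separable.

\step{3}{Choosing the starting point}
Let $\Xi$ be the set that Proposition \ref{prop:tori} gives for $d$, and let $W$ be the Weyl group. If $p(\rho)\in X(k)$, then the image of $a$ in $T/W$ is $k$-rational. So $a$ is defined over an extension of $k$ of degree at most $|W|$. The roots of unity in all such extensions have order dividing a single integer $M$. Remove from $U$ the proper closed set on which $A_1$ is conjugate to some $a\in T$ with $\chi(a)^M=1$ for some $\chi\in\Xi$.

The image $p(U)$ contains a dense open subset of $X$. So there is $\rho\in U(\Qb)$ with $p(\rho)\in\Omega$. For this $\rho$, no $\chi(a)$ with $\chi\in\Xi$ is a root of unity.

\step{4}{Twisting}
Let $L\supset k$ be a number field with $a\in T(L)$. Apply Proposition \ref{prop:tori} to $a^{m_0}$ and the irreducible factors of the $F_j$. The set $\{z\in T\mid\rho_z\in U\}$ is an open neighborhood of the identity. So there is a multiple $m$ of $m_0$ such that $\rho_{a^m}\in U$ and no $F_j(a^m,y)$ has a root in $L$. The point $p(\rho_{a^m})=\tau^mp(\rho)$ lies in $\Omega\setminus Z$ and lifts to no $Y_j(k)$.
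\end{proof}

\section{Zariski density and Hilbert irreducibility over $\ZZ$}\label{sec:dense}

From now on $n=0$. The image of $\Hom(\pi,G(\ZZ))$ in $X$ is invariant under the mapping class group. So Theorem \ref{thm:closed} follows from Theorem \ref{thm:orbit}(2) and the next proposition. As in \cite{CL}, we spread out known integral points by Dehn twists. Our starting points are the representations that extend over a handlebody.

\begin{proposition}\label{prop:dense}
The set $\Hom(\pi,G(\ZZ))$ is Zariski dense in $R$.
\end{proposition}

\begin{proof}
Let $F$ be the quotient of $\pi$ by the normal closure of the $b_i$. It is free on the images $x_i$ of the $a_i$. Put $R_F=\Hom(F,G)\subset R$. Since $G(\ZZ)$ is Zariski dense in $G$, the closure of $\Hom(\pi,G(\ZZ))$ has an irreducible component $V$ containing $R_F$. We show that $V=R$.

\step{1}{Flows that preserve $V$}
Let $\Gamma_F<\Gamma$ be the handlebody subgroup, which consists of the elements preserving the kernel of $\pi\to F$. It preserves $R_F$ and surjects onto $\Aut(F)$ \cite{Gri}. For $\gamma\in\Gamma_F$, the component $\gamma V$ is invariant under some $\tau^m$ with $m\ge1$. It contains $R_F$, so $A_1$ is dominant on it. At a very general point of $\gamma V$, the powers of $A_1^m$ are therefore dense in the torus $Z_G(A_1)$. Hence the flows of the $\xi_i$ preserve $\gamma V$, and the flows of the $\gamma_*^{-1}\xi_i$ preserve $V$.

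Fix $\rho\in R_F$ with $\langle A_1,A_2\rangle$ Zariski dense in $G$. It is a smooth point of $R$. It suffices to show that $T_\rho R_F$ and the vectors $(\gamma_*^{-1}\xi_i)(\rho)$ span $T_\rho R$. Composing finitely many of the flows then gives a holomorphic map $R_F\times\CC^N\to R$ that has image in $V$ and is a submersion at $(\rho,0)$.

\step{2}{Reducing to primitive elements}
We have $T_\rho R=Z^1(\pi,\g)$ and $T_\rho R_F=Z^1(F,\g)$, and the latter contains all coboundaries. The subspace $H^1(F,\g)\subset H^1(\pi,\g)$ is Lagrangian for Goldman's symplectic form \cite{Gol84}, because it has half the dimension and $H^2(F,\CC)=0$. Up to sign, $\gamma_*^{-1}\xi_i$ represents the Hamiltonian vector field of the function $\theta_i(\rho(\gamma^{-1}a_1))$ \cite{Gol86}. As $\gamma$ ranges over $\Gamma_F$, the image of $\gamma^{-1}a_1$ ranges over all primitive elements of $F$.

So if the vectors of Step 1 do not span, there is a cocycle $v\in Z^1(F,\g)$, not a coboundary, along which $\theta_i(\rho(w))$ has derivative zero for all $i$ and all primitive $w\in F$. The $\theta_i$ generate the ring of class functions, so the same holds for $\tr\Ad\rho(w)$.

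\step{3}{The cocycle is a coboundary}
The cocycle $v$ defines a homomorphism $\rho_v:F\to\g\ltimes G$. The nonzero regular function $\lambda(Y,A)=\tr(\ad Y\circ\Ad A)$ vanishes at $\rho_v(w)$ for every primitive $w$. Let $M$ be the Zariski closure of $\rho_v(\langle x_1,x_2\rangle)$. For $i\ge3$, every element of $x_i\langle x_1,x_2\rangle$ is primitive, so $\lambda$ vanishes on $\rho_v(x_i)M$. In particular $M\ne\g\ltimes G$.

The group $M$ surjects onto $G$, so $M\cap\g$ is an ideal of $\g$, and hence zero. Thus $M$ is a Levi subgroup, and it is conjugate to $G$ by an element of $\g$. After changing $v$ by a coboundary we have $M=G$ and $v(x_1)=v(x_2)=0$. Then $\tr(\ad v(x_i)\circ\Ad A)=0$ for all $A\in G$ and $i\ge3$. Differentiating at $A=1$ shows that $v(x_i)$ is orthogonal to $\g$ for the Killing form. So $v=0$, a contradiction.
\end{proof}

This completes the proof of Theorem \ref{thm:closed}. The hypothesis $g\ge3$ is needed for the argument as it stands. For $G=\SL_2$ and a closed surface of genus two, the reducible representations form a $\Gamma$-invariant divisor in the nine-dimensional variety $R$, so Proposition \ref{prop:nodiv} fails.

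\begin{question}\label{q}
Does Theorem \ref{thm:closed} hold for $g=2$? Does Theorem \ref{thm:orbit}(1) hold on every normalized component of $X$ when $g\le2$?
\end{question}

\end{document}
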